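\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\rr}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\PP}{\mathcal P}
\newcommand{\UU}{\mathcal U}
\newcommand{\al}{\alpha}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\g}{\gamma}
\newcommand{\G}{\Gamma}
\newcommand{\ka}{\kappa}
\newcommand{\w}{\omega}
\newcommand{\p}{\partial}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{ttt}{Theorem}
\newtheorem{lll}[ttt]{Lemma}
\newtheorem{ppp}[ttt]{Proposition}
\newtheorem{ccc}[ttt]{Corollary}
\newtheorem*{mainstep}{Theorem \ref{atlas}}

\begin{document}
\title{Quasiconformal actions of hyperbolic groups on spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that, for any finite $r$, every hyperbolic group is a discrete, uniformly quasiconformal group of $C^r$ diffeomorphisms of some sphere.
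\end{abstract}
\maketitle

\section{Introduction.}

A problem of Kapovich \cite{K} asks whether every hyperbolic group $G$ has a discrete action on some sphere $S^n$ that is uniformly quasiconformal, meaning that the dilatations of all elements have a common bound. A positive answer makes every hyperbolic group a Kleinian group up to bounded distortion. The expected answer has been negative, with Kazhdan groups as the likely counterexamples, because an infinite group with property (T) is never a discrete group of M\"obius transformations.

In \cite{S,T1}, Sullivan and Tukia show that a uniformly quasiconformal group on $S^2$ is conjugate to a M\"obius group. Exotic examples in higher dimensions appear in \cite{T2,FSk}. For a general hyperbolic group there are three partial results. Bonk and Schramm \cite{BS}, using Assouad's theorem \cite{A}, embed $\p G$ quasisymmetrically in a sphere, but $G$ does not act on that sphere. Mineyev \cite{M} makes the action conformal, but only on $\p G$. Farrell and Lafont \cite{FL} extend the action of a torsion free $G$ from $\p G$ to a closed ball, but only by homeomorphisms.

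Here we use the metric that Mineyev and Yu \cite{MY} built for the Baum-Connes conjecture to answer Kapovich's question positively. The action we obtain is by $C^r$ diffeomorphisms, for any prescribed finite $r$ (Theorem~\ref{main}). We know of no earlier construction of a faithful $C^1$ action of a general hyperbolic group on a closed manifold.

Most of the work goes into the following statement.

\begin{mainstep}
Let $G$ be an infinite hyperbolic group and $r\ge1$ an integer. There are a compact $G$-space $M\supset\p G$ and, for each $\w\in\p G$, a homeomorphism $\Phi_\w$ of $M\setminus\{\w\}$ onto a Euclidean space, such that the following hold.
\begin{itemize}
\item[(1)] $G$ acts on $M$ as a convergence group with limit set $\p G$, and cocompactly on $M\setminus\p G$.
\item[(2)] Each map $\Phi_{g\w}\circ g\circ\Phi_\w^{-1}$ is a similarity.
\item[(3)] The maps $\Phi_{\w'}\circ\Phi_\w^{-1}$ are $C^r$ diffeomorphisms with uniformly bounded dilatation.
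\end{itemize}
\end{mainstep}

The property of the metric of \cite{MY} that we use is the exponential decay of its double differences, at some rate $\al$. It implies that anything built locally from the distance to $\w$ forgets $\w$ at a comparable rate. We construct a flow toward $\w$ on a fixed $G$-manifold, which contracts conformally at a much smaller rate $\ka$. The chart $\Phi_\w$ is its orbit space. Two such charts then differ near $\p G$ by a similarity, up to an order proportional to $\al/\ka$. The flow stores its own past in an auxiliary vector, a device suggested by Assouad's embedding and by Takens' delay coordinates \cite{Ta}.

Section 2 recalls the metric and introduces heights. Section 3 constructs a manifold $Y$ on which one can move toward a nearby probability measure on $G$. Section 4 trivializes vector bundles over $Y$. Section 5 defines the flows, and section 6 turns them into charts and proves Theorem~\ref{atlas}. Section 7 contains the main theorem and its consequences.

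\section{Hyperbolic groups and heights.}

This section fixes the metric and derives from it an averaged family of geodesic rays. Throughout, $G$ is an infinite hyperbolic group.

\subsection{The metric.}

\begin{ttt}[{\cite[Propositions 10 and 13, Theorem 17]{MY}}]\label{MY}
There is a left invariant metric $d$ on $G$, quasiisometric to a word metric, with the following properties.
\begin{itemize}
\item[(1)] If $z$ lies on a word geodesic from $x$ to $y$, then $d(x,z)+d(z,y)-d(x,y)$ is uniformly bounded.
\item[(2)] There is $\al>0$ such that, whenever $d(x,x')\le R$ and $d(y,y')\le R$,
$$|d(x,y)-d(x',y)-d(x,y')+d(x',y')|\le C_Re^{-\al d(x,y)}.$$
\end{itemize}
\end{ttt}

Balls $B(x,R)$ and Gromov products refer to $d$. By (1), $(G,d)$ is hyperbolic, and word geodesics are $d$-geodesics up to an additive error. Sum (2) over the edges of a word geodesic from $y$ to $y'$, and decrease $\al$ so that $\al\le1$. For $d(x,x')\le R$ and all $y,y'$, this gives
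\begin{equation}\label{dd}
|d(x,y)-d(x',y)-d(x,y')+d(x',y')|\le C_Re^{-\al(y|y')_x}.
\end{equation}

\subsection{Heights.}
A {\sf height} toward $\w\in\p G$ is a function $b:G\to\rr$ with
$$b(x')-b(x)=\lim_{y\to\w}\big[d(x,y)-d(x',y)\big].$$
The limit exists by (\ref{dd}), and $b$ is determined by $\w$ up to an additive constant. Put
$$m(x,y):=\tfrac12\big[b(x)+b(y)+d(x,y)\big]\ge\max\{b(x),b(y)\}.$$
Up to a bounded error, this is the height at which the rays from $x$ and $y$ to $\w$ merge. Let
$$\Sigma_t(x,s):=\{u\in G : |b(u)-s|\le t,\ m(x,u)\le b(u)+t\}.$$
Fix $\de\ge1$ such that $\Sigma_\de(x,s)\ne\emptyset$ for $s\ge b(x)-1$, and
\begin{equation}\label{ultra}
m(x,z)\le\max\{m(x,y),m(y,z)\}+\de .
\end{equation}
Then $\Sigma_t(x,s)$ has diameter at most $6t+2\de$.

Fix smooth functions $\chi,\theta:\rr\to[0,1]$ such that $\chi=1$ on $[-1,1]$, $\chi=0$ outside $(-2,2)$, $\theta=0$ on $(-\infty,1]$, and $\theta=1$ on $[2,\infty)$. For $s\ge b(x)-1$, let $\g(x,s)=\g_b(x,s)$ be the probability measure on $G$ proportional to
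$$u\mapsto\chi\Big(\frac{b(u)-s}{\de}\Big)\,\chi\Big(\frac{m(x,u)-b(u)}{\de}\Big).$$
It is smooth in $s$ and supported in $\Sigma_{2\de}(x,s)$. We extend it linearly in the first variable.

\begin{lll}\label{rays}
Let $b,b'$ be heights toward $\w,\w'$ with $b(1)=b'(1)=0$, and let $x,x'\in B(1,R)$. Whenever the terms are defined,
\begin{align*}
\big|\p_s^k\big(\g_b(x,s)-\g_b(x',s)\big)\big|_1&\le C_{R,k}\,e^{-\al s},\\
\big|\p_s^k\big(\g_b(x,s)-\g_{b'}(x,s)\big)\big|_1&\le C_{R,k}\,e^{-\al((\w|\w')_1-s)}.
\end{align*}
\end{lll}

\begin{proof}
Boundedly many points $u$ are involved, and the normalizing sums are at least $1$. So it is enough to compare the arguments of $\chi$. By (\ref{dd}), $m(x,u)-m(x',u)=O(e^{-\al(u|\w)_x})$, and $(u|\w)_x\ge b(u)-b(x)$. This gives the first bound. Summing (\ref{dd}) along a geodesic from $1$ to $u$ gives $b(u)-b'(u)=O(e^{-\al((\w|\w')_1-d(1,u))})$, and hence the second.
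\end{proof}

\subsection{Regular families.}
Let $G$ act smoothly on a manifold. An equivariant family $f^\w$, $\w\in\p G$, of smooth functions, sections or vector fields is {\sf $\lambda$-regular} if, for each compact set $Q$ and each $k$,
$$\|f^\w-f^{\w'}\|_{C^k(Q)}\le C_{Q,k}\,e^{-\lambda(\w|\w')_1}.$$
By equivariance, the same bound holds on $xQ$ with $(\w|\w')_x$ in the exponent. Regularity is preserved by smooth operations and, by Gronwall's inequality, by flowing for a bounded time.

\section{Definition and properties of the manifold $Y$.}

The aim of this section is a finite dimensional substitute for the convex set of probability measures on $G$.

Choose $h\ge0$ with $|B(x,R)|\le Ce^{hR}$, and put $\beta:=20h+1$. Let $\ell$ be a large number and $\eta:=e^{-\beta\ell/2}$. Constants denoted $C$, $C_0$, $R_0$ depend only on $(G,d)$, and $\ell$ is large compared with all of them. In particular $\eta\,|B(1,9\ell)|\le1/24$. Put
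$$t_0:=\log(16/\eta),\qquad R_2:=20\ell(t_0+1)+8\ell,\qquad R_1:=10R_2 .$$

Let $\HH$ be a finite sum of copies of the real space $\ell^2(G)$, to be fixed in Lemma~\ref{bundle}. The first copy has basis $(e_x)_{x\in G}$, and we regard measures on $G$ as vectors in it. For $\nu\in\HH$ write $a_x:=\langle\nu,e_x\rangle$, and call $x$ {\sf active} if $a_x>\eta$.

Let $\Theta$ be a smooth convex function that vanishes exactly on $(-\infty,\eta]$, with $\Theta'\le1$ and $\Theta(2\eta)\ge\eta/2$. For any positive weights $w_x$, the function $\psi(\nu):=\sum_x\Theta(a_x)w_x$ is smooth and convex on $\HH$. So for a probability measure $T$,
\begin{equation}\label{convex}
D\psi(\nu)(T-\nu)\le\psi(T)-\psi(\nu)\le\max_{x\in\supp T}w_x-\psi(\nu).
\end{equation}
For $c\in G$, let $\f_c(\nu):=\sum_x\Theta(a_x)e^{\beta d(x,c)}$.

\begin{lll}\label{center}
If $\nu$ has an active point and $c_0$ minimizes $c\mapsto\f_c(\nu)$, then $\f_c(\nu)\ge C^{-1}\f_{c_0}(\nu)\,e^{\beta d(c,c_0)}$ for all $c\in G$.
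\end{lll}

\begin{proof}
Let $t$ be a large constant. The claim is clear if $d(c,c_0)\le t$. Otherwise take $c'$ on a geodesic from $c_0$ to $c$, at distance about $t$ from $c_0$. By hyperbolicity,
$$d(x,c')\le\max\{d(x,c_0)-t,\ d(x,c)-d(c,c_0)+t\}+O(1),$$
with an error independent of $t$. Hence
$$\f_{c_0}\le\f_{c'}\le Ce^{-\beta t}\f_{c_0}+Ce^{\beta t-\beta d(c,c_0)}\f_c .$$
Choose $t$ so that $Ce^{-\beta t}\le1/2$.
\end{proof}

On the set of vectors with an active point, $\f:=(\sum_c\f_c^{-1})^{-1}$ is therefore smooth, and $\f\le\f_{c_0}\le C_0\f$. Let $\mu(\nu)$ be the probability measure proportional to $c\mapsto\chi(\f_c/(C_0\f))$. We call the points of its support the {\sf centers} of $\nu$. They include $c_0$ and form a set of diameter at most some $R_0\ge100\de$. If $\max a_x\ge2\eta$, then Lemma~\ref{center} gives, for every center $c$ and every $u\in G$,
\begin{equation}\label{lower}
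\f_u(\nu)\ge C^{-1}\eta\,e^{\beta d(u,c)} .
\end{equation}

Let $\PP$ be the Rips complex of probability measures on $G$ whose support has diameter at most $10R_0$. A map on $\PP$ is called smooth if it is locally the restriction of a smooth map of finitely many coordinates.

\begin{lll}\label{bundle}
For a suitable $\HH$, there is a smooth equivariant map $\Pi$ from $\PP$ to the orthogonal projections of some finite rank on $\HH$, locally involving finitely many coordinates of $\HH$, such that $\Pi(\mu)e_x=e_x$ whenever $d(x,\supp\mu)\le R_1$.
\end{lll}

\begin{proof}
We use a theorem of L\"uck and Oliver \cite[Corollary 2.7]{LO}: a finite dimensional proper $G$-complex with isotropy groups of bounded order carries a $G$-vector bundle whose fibers are nonzero multiples of the regular representations of the isotropy groups. Let $L_0$ be such a bundle over $\PP$, regarded as a real bundle. Let $N(\mu)$ be the $(R_1+10R_0)$-neighborhood of $\supp\mu$.

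Finite subgroups act freely on $G$. So there are a number $k$ and finitely many invariant open sets covering $\PP$, each carrying equivariant bundle maps $S_i:\ell^2(G)\to L_0^k$ and $B_i:L_0^k\to\ell^2(G)$ with $B_iS_ie_x=e_x$ for $x\in N(\mu)$. These maps locally involve finitely many coordinates. Take an invariant partition of unity $\sum\rho_i^2=1$, and put $S:=\bigoplus\rho_iS_i$ and $B:=\sum\rho_iB_i$. Then $BSe_x=e_x$ for $x\in N(\mu)$.

In the same way, embed $\bigoplus_iL_0^k$ equivariantly in a finite sum of copies of $\ell^2(G)$ by a map $\iota$. The map $(B,\iota(1-SB))$ is injective on each fiber and sends $Se_x$ to $(e_x,0)$ for $x\in N(\mu)$. The projections $\Pi'(\mu)$ onto its image have all the required properties except smoothness.

Approximate $\Pi'$ by a combination of its values at nearby points, using a fine smooth equivariant partition of unity. The result still fixes $e_x$ for $d(x,\supp\mu)\le R_1$. Let $\Pi$ be its spectral projection for the part of the spectrum near $1$.
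\end{proof}

The {\sf window} of $\nu$ is the $R_1$-neighborhood of its set of centers. Let $E_\nu$ be the range of $\Pi(\mu(\nu))$. We define $Y$ to be the set of $\nu\in\HH$ such that $\nu$ has an active point, $a_x<\eta$ outside the window, and $\nu\in E_\nu$.

The first two conditions are open. Near a point with window $N$, the measure $\mu(\nu)$ depends only on $(a_x)_{x\in N}$, and $E_\nu\supset\ell^2(N)$. So $Y$ is locally an open part of a vector bundle over an open subset of $\rr^N$. Thus $Y$ is a submanifold of $\HH$ on which $G$ acts properly, and $E$ is a $G$-bundle over $Y$ of rank $\dim Y$. Every probability measure whose support has diameter at most $\ell$ lies in $Y$.

For a probability measure $T$ supported in the window of $\nu\in Y$, put
$$X_T(\nu):=T-\nu+\dot\Pi\nu,$$
where $\dot\Pi$ is the derivative of $\Pi\circ\mu$ at $\nu$ in the direction $T-\nu$. The last term is orthogonal to $E_\nu$, so it does not affect the coordinates in the window. Differentiating the equation $\Pi\nu=\nu$ now shows that $X_T(\nu)$ is tangent to $Y$. We call $T$ {\sf admissible} at $\nu$ if each point of its support is within $3\ell$ of a center.

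\begin{ppp}\label{lyap}
There are an open invariant set $Y_0\subset Y$ with cocompact closure, on which $\max a_x\ge2\eta$, and an invariant locally Lipschitz function $f:Y_0\to[0,\infty)$, with the following properties.
\begin{itemize}
\item[(1)] The set $\{f\le2\}$ is cocompact.
\item[(2)] $f(\nu(t))\le e^{-t}f(\nu(0))$ along any curve in $Y_0$ satisfying $\dot\nu=X_{T(t)}(\nu)$ with $T(t)$ admissible.
\item[(3)] If $\nu\in Y$ is within $\eta/8$ of a measure admissible at $\nu$, then $\nu\in Y_0$ and $f(\nu)=0$.
\end{itemize}
\end{ppp}

\begin{proof}
We follow the usual scheme for converse Lyapunov theorems, as in \cite{LSW}. Given any probability measure $T$, form $T[\nu]$ by replacing each $e_x$ with $\lambda e_x+(1-\lambda)\mu(\nu)$, where $\lambda$ is the $\mu(\nu)$-mass of $B(x,3\ell+R_0)$. Then $T[\nu]$ is smooth in $\nu$, uniformly in $T$. It equals $T$ when $T$ is admissible, and it is always supported within $4\ell$ of every center. A {\sf trajectory} is a solution of $\dot\nu=X_{T(t)[\nu]}(\nu)$, where $T(t)$ is arbitrary and measurable. Write $T_t:=T(t)[\nu(t)]$.

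Along a trajectory, (\ref{convex}) and Lemma~\ref{center} give
$$\dot\f=\f^2\sum_c\f_c^{-2}\dot\f_c\le\f^2\sum_c\f_c^{-2}e^{\beta(d(c,c_0)+4\ell)}-\f\le\tfrac12\Lambda-\f ,$$
where $\Lambda:=Ce^{4\beta\ell}$ with $C\ge 2$. So the condition $\f<\Lambda$ persists. It implies that every $x$ with $a_x\ge2\eta$ is within $5\ell$ of every center.

Let $Q$ be the set of nonnegative functions on $G$ of mass at most $1$ whose support has diameter at most $R_2$. Put
\begin{align*}
Y_0&:=\{\nu\in Y:\ \f<\Lambda,\ \max a_x>4\eta,\ \dist(\nu,Q)<\eta/4\},\\
Y_1&:=\{\nu\in Y:\ \f\le\tfrac34\Lambda,\ \max a_x\ge5\eta,\ \dist(\nu,Q)\le\eta/8\}.
\end{align*}
Note that the conditions $\max a_x\ge2\eta$, $\|\nu\|\le2$, and $a_x\le\eta/2$ at distance more than $R_1/2$ from the centers, confine $\nu$ to a cocompact subset of $Y$. This applies to $Y_0$.

We claim that a trajectory starting in $Y_0$ exists for all time and lies in $Y_1$ for $t\ge t_0$. Write $\nu(0)=\nu_0+e(0)$ with $\nu_0\in Q$ and $\|e(0)\|<\eta/4$. Consider the largest interval in $[0,2t_0]$ on which the trajectory exists and its centers stay within $3R_2$ of the initial ones. There we write
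\begin{equation}\label{duhamel}
\nu(t)=e^{-t}\nu_0+\int_0^te^{u-t}\,T_u\,du+e(t).
\end{equation}
The first two terms are supported within $R_1/2$ of the centers. Hence $e(t)\in E_{\nu(t)}$, while $\dot e+e$ is orthogonal to $E_{\nu(t)}$. Therefore $\|e(t)\|=e^{-t}\|e(0)\|$.

Suppose that $a_x\ge4\eta$ at some moment. For the next $\log2$ units of time, $a_x\ge2\eta$, so the centers lie in $B(x,5\ell)$ and $T_t$ is supported in $B(x,9\ell)$. After any time between $\log\frac43$ and $\log2$, the integral in (\ref{duhamel}) has mass at least $1/4$ on $B(x,9\ell)$. Some coordinate is then at least $6\eta-\eta/4$. By iteration, $\max a_x\ge3\eta$ throughout, and $\max a_x\ge5\eta$ for $t\ge\log\frac43$. Moreover, the centers move at most $20\ell(t+1)$ in any period of length $t$.

The trajectory thus stays in a cocompact set, and the interval is all of $[0,2t_0]$. For $t\in[t_0,2t_0]$, the integral over $[t-t_0,t]$ belongs to $Q$. The rest of (\ref{duhamel}) has norm at most $2e^{-t_0}=\eta/8$. So $\nu(t)\in Y_1$, and repeating the argument proves the claim.

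Let $f(\nu)$ be the supremum of $e^t\dist(\nu(t),Y_1)$ over $t\ge0$ and over all trajectories starting at $\nu$. Only $t\le t_0$ matters, so $f$ is locally Lipschitz. It satisfies (2). Since $f\ge\dist(\cdot,Y_1)$, it satisfies (1) after multiplication by a large constant.

In the situation of (3), take $\nu_0$ to be the admissible measure. Initially $\f\le\Lambda/2$ and $\max a_x\ge20\eta$. For $t\le t_0$, the first two terms of (\ref{duhamel}) together lie in $Q$. So the trajectory never leaves $Y_1$, and $f(\nu)=0$.
\end{proof}

For a height $b$, define the height of $\nu\in Y$ by
$$H_b(\nu):=-\beta^{-1}\log\sum_x\Theta(a_x)e^{-\beta b(x)} .$$
On $Y_0$, it differs by a bounded amount from the height of any center or active point.

\begin{lll}\label{climb}
Let $T$ be admissible at $\nu\in Y_0$. If $b\ge b(c)+\frac23\ell$ on $\supp T$ for some center $c$, then $X_TH_b(\nu)\ge1/(2\beta)$.
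\end{lll}

\begin{proof}
Let $\psi:=e^{-\beta H_b}$. Letting $u\to\w$ in (\ref{lower}) gives $\psi(\nu)\ge C^{-1}\eta\,e^{-\beta b(c)}$. This is at least twice $e^{-\beta(b(c)+2\ell/3)}$. By (\ref{convex}), $X_T\psi\le-\psi/2$.
\end{proof}

\section{Parallelisms.}

We next obtain a matrix valued counterpart of the heights, and use it to label the points of $G$ by almost orthogonal vectors.

A {\sf parallelism} of a Euclidean bundle $F$ over $Y$ is a smooth family of isometries $U(\nu,\nu'):F_{\nu'}\to F_\nu$ with $U(\nu,\nu')U(\nu',\nu'')=U(\nu,\nu'')$. Given a family $U^\w$ of parallelisms, we write $F^\w$ for the Euclidean space of parallel sections of $U^\w$. Evaluation identifies $F^\w$ with each fiber.

\begin{ppp}\label{parallel}
The bundle $E$ has an $\al/2$-regular family of parallelisms.
\end{ppp}

\begin{proof}
The range of $\Pi$ has an isometric parallel transport along paths in $\PP$, given by $\dot v=\dot\Pi v$. Normalize $b(1)=0$, and put $s_0:=R_0+\sum_x\mu(\nu)_xb(x)$. Consider the path in $\PP$ that runs linearly from $\mu(\nu)$ to $\g(\mu(\nu),s_0)$, and then follows $s\mapsto\g(\mu(\nu),s)$.

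For large $t$, define $U_t(\nu,\nu')$ as follows. Transport along the path of $\nu'$ up to $s=t$, then along the segment to $\g(\mu(\nu),t)$, and then back along the path of $\nu$. Let $\nu,\nu'$ range over a compact set. By Lemma~\ref{rays}, on $[t,t+1]$ the two paths are $O(e^{-\al t})$ apart, and their derivatives in $\nu,\nu'$ are $O(e^{-\al t})$. Hence the transports up to time $t$ are bounded in $C^k$, uniformly in $t$, and $U_{t+1}-U_t=O(e^{-\al t})$ in $C^k$. The limit $U^\w$ is smooth and equivariant in $\w$. It is a parallelism, because for any three points the triangle formed by the segments at height $t$ shrinks to a point.

Let $\Delta:=(\w|\w')_1$. The second bound of Lemma~\ref{rays} gives $U^\w_t-U^{\w'}_t=O(e^{-\al(\Delta-t)})$ in $C^k$. Take $t=\Delta/2$.
\end{proof}

We record a consequence. Let $g\ne1$ have finite order and fix $\w$. It has an orbit in $G$ of diameter at most $\ell$, so it fixes the uniform measure $\nu\in Y$ on that orbit. It permutes nontrivially the vectors $e_x\in E_\nu$ for $x$ in the orbit. Therefore
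\begin{equation}\label{faithful}
g\text{ acts nontrivially on }E^\w .
\end{equation}

\begin{ppp}\label{colors}
For all $R\ge1$ and $\ep>0$, there are a Euclidean $G$-bundle $F$ over $Y$, an $\al/2$-regular family of parallelisms of $F$, and unit vectors $v^\w_x\in F^\w$, $x\in G$, with the following properties.
\begin{itemize}
\item[(1)] $gv^\w_x=v^{g\w}_{gx}$, and $v_1^\w-v_1^{\w'}=O(e^{-\al(\w|\w')_1/2})$ in $C^k$ on compact sets.
\item[(2)] $|\langle v^\w_x,v^\w_y\rangle|\le\ep$ whenever $0<d(x,y)\le R$.
\end{itemize}
\end{ppp}

\begin{proof}
For a finite set $S\subset G$, consider the bundle
$$F_0:=\rr\oplus\rr^S\oplus\mathbb C\oplus\operatorname{Hom}(E_{e_1},E),$$
where $G$ acts only through $E$. We give the first two summands the trivial parallelism, the third the parallelism $e^{i(H_b(\nu')-H_b(\nu))/R}$, and the fourth that of Proposition~\ref{parallel}. Let $u_x$ be the parallel section whose value at the point $e_x\in Y$ is
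$$\big(1,\ (b(xy)-b(x))_{y\in S},\ 1,\ x\big).$$
The last entry is the map $E_{e_1}\to E_{e_x}$ given by $x$.

Fix $\w$ and $g\ne1$ in $B(1,R)$. We show that $u_g\ne u_1$ if $S$ is large. If $g\w\neq\w$, the second components differ for large $S$. If $b(g)\ne b(1)$, the third components differ. Otherwise $g$ fixes $b$, and so it has finite order. Then $u_g=gu_1$, and the fourth components differ by (\ref{faithful}).

The inequality $u_g\ne u_1$ is open in $\w$, so one set $S$ serves all $\w$ and $g$. Distinct vectors with first entry $1$ are not proportional. By compactness, the unit vectors $u_x/|u_x|$ have inner products bounded away from $\pm1$ for $0<d(x,y)\le R$. Take a high tensor power of $F_0$ and of these vectors.
\end{proof}

For use in section 7, we add to $F$ a trivial line with the trivial parallelism, orthogonal to all the $v_x$. For a finitely supported function $T$ on $G$, put $v(T):=\sum_xT_xv_x$.

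\section{Definition and properties of the vector fields $V^\w$.}

We now define the flow toward $\w$. A state consists of a position $\nu$, a memory $z$, and a time $s$. The memory records a point far ahead on the ray from $\nu$. The position follows what was recorded earlier.

\subsection{The constants.}
The following constants depend only on $Y$ and the parallelisms of $E$. We write $C_Y$ for other constants of this kind.

Choose $A$ so large that, if $\nu\in Y_0$ and $|s-H_b(\nu)|\ge A/4$, then for every center or active point $x$ the number $s-b(x)$ has the sign of $s-H_b(\nu)$ and absolute value at least $10\ell$. Choose $0<\rho_0\le1$ with $\rho_0|X_TH_b|\le1/2$ on $Y_0$, for all admissible $T$.

Let $\G$ be a fixed probability measure supported within $2\ell$ of the centers of $\nu\in Y_0$. Let $w\in E^\w$ be the parallel section with value $\nu-\G$ at $\nu$. The derivative $\p_\nu w$ sends a tangent vector $\xi$ to $\Pi\xi+O(\|\nu-\G\|\,\|\xi\|)$. Moreover, $\xi-\Pi\xi=(D_\xi\Pi)(\nu-\G)$ has the same bound as that error. So we can choose $\ep_0\le\eta/16$ such that
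\begin{equation}\label{dw}
\|(\p_\nu w)^{-1}\|\le2\qquad\text{whenever}\quad\|\nu-\G\|<2\ep_0 .
\end{equation}

Lemma~\ref{exact} below provides a constant $C_1$ that depends only on $G$ and $\ell$. Put $N:=4\beta+4+4C_1/\ep_0$. Let $C_2$ be an upper bound for $3(C_1+1)$ and for $N\|X_T\|$ on $Y_0$, with $T$ admissible.

\begin{lll}\label{morse}
There is $M_0$ with the following property. Let $\nu(s)$ be a curve in $Y_0$ of speed at most $C_2$, with $|s-H_b(\nu(s))|\le2A$. If $c$ is a center at time $s$ and $x_0$ is a center at an earlier time, then $m(x_0,c)\le s+M_0$.
\end{lll}

\begin{proof}
Centers at times at most $\de$ apart are a bounded distance apart, and their heights differ from the time by a bounded amount. So the claim holds for such pairs, with $M_0-\de$ in place of $M_0$, if $M_0$ is large. Now use (\ref{ultra}) and induction, in time steps of length $\de$.
\end{proof}

Choose $W\ge4\ell$ so that, in this situation, $\Sigma_{16\de}(x_0,s)\subset B(c,W)$ whenever $s\ge b(x_0)$.

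Fix $r\ge1$ and put $\ka:=\al/(8r)$. Let $n_0$ bound the cardinality of the sets $\Sigma_{4\de}(x,s)$. For a large number $L$, put
$$\zeta:=\frac{\ka e^{-\ka L}}{3n_0},\qquad t_1:=L+\ka^{-1}\log(30/\zeta).$$
We take $L$ so large that it exceeds, and $e^{-\al L}/(\ka\zeta)$ is small compared with, the constants depending only on $Y$ that occur below. Finally, we apply Proposition~\ref{colors} with $\ep=\zeta/10$. We take $R$ so large that, along any curve as in Lemma~\ref{morse}, points within $3W$ of the centers at time $s$ are within $R$ of $\supp\g(\mu(\nu(s')),s'+L)$ for $s-t_1\le s'\le s$.

\subsection{The vector fields.}
Let $Z$ be the $G$-manifold of triples $(\nu,z,\tau)$ with $\nu\in Y_0$, $z\in F_\nu$, $|z|<3$, and $|\tau|<2A$. Given a height $b$ toward $\w$, we regard $z$ as an element of $F^\w$ and use the coordinates $(\nu,z,s)$, where $s:=\tau+H_b(\nu)$. Put
\begin{align*}
I&:=\g(\mu(\nu),s+L),\\
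p_u&:=\theta\Big(\frac{\langle z,v_u\rangle}{\zeta}\Big)\,\chi\Big(\frac{b(u)-s}{4\de}\Big)\,\mu(\nu)\big(B(u,W)\big),\\
J&:=\sum_u\theta\Big(\frac{2\langle z,v_u\rangle}{\zeta}\Big)\,\chi\Big(\frac{b(u)-s}{8\de}\Big)\,\mu(\nu)\big(B(u,2W)\setminus B(u,2\ell)\big).
\end{align*}
Write $|p|:=\sum_u p_u$, and let $\G:=p/|p|$ where $|p|>0$. Thus $I$ is what is being recorded, $\G$ is what is read from the memory, and $J$ detects stray records.

For $c,u\in G$, let $T(c,u):=e_u$ if $d(c,u)\le3\ell$. Otherwise, let $T(c,u)$ be the uniform measure on the points that lie on word geodesics from $c$ to $u$ at distance $\ell$ from $c$, up to a fixed bounded error. Define the admissible measure
$$T:=\sum_c\mu(\nu)_c\Big[\theta(4|p|)\sum_u\G_uT(c,u)+\big(1-\theta(4|p|)\big)\,\g(c,b(c)+\ell)\Big].$$
Let $\rho:\rr\to[\rho_0,N]$ be smooth, with $\rho=\rho_0$ on $(-\infty,-A/2]$ and $\rho=N$ on $[-A/4,\infty)$. Our first vector field is
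$$V':\qquad\dot\nu=\rho(\tau)X_T(\nu),\qquad\dot z=\ka\,(v(I)-z),\qquad\dot s=1 .$$

We correct it on the open set
$$\UU:=\{|p|>1/2,\ J<1,\ \|\nu-\G\|<2\ep_0\}$$
so that it has a conserved quantity. Put
$$S(\nu,s):=\lim_{t\to\infty}\Big[\int_s^t\ka e^{\ka\sigma}v\big(\g(\mu(\nu),\sigma+L)\big)\,d\sigma-\int_{b(1)}^t\ka e^{\ka\sigma}v\big(\g(1,\sigma+L)\big)\,d\sigma\Big].$$
The limit exists by Lemma~\ref{rays}, since $\ka<\al$. Replacing $1$ by another base point changes $S$ by a constant. The same lemma gives
\begin{equation}\label{dS}
\p_sS=-\ka e^{\ka s}v(I),\qquad\|\p_\nu S\|\le C_Ye^{\ka s}e^{-\al L}.
\end{equation}
Let $w\in E^\w$ be the parallel section with value $\nu-\G$ at $\nu$, and define on $\UU$
\begin{equation}\label{chart}
\Phi_b:=\big(e^{\ka s}z+S(\nu,s),\ e^{\ka s}w\big)\in F^\w\oplus E^\w .
\end{equation}

\begin{lll}\label{exact}
\begin{itemize}
\item[(1)] On $\{|p|>1/2,\ J<1\}$, the measure $\G$ is supported within $2\ell$ of the centers, $\p_\nu\G=0$, $\|\p_z\G\|\le C_Y/\zeta$, and $\|V'\G\|\le C_1$.
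\item[(2)] The map $(\Phi_b,s)$ is a local diffeomorphism on $\UU$. Let $V''$ be the vector field on $\UU$ with $\dot\Phi_b=0$ and $\dot s=1$. It satisfies $\|\dot\nu\|\le C_2$ and $|\dot z-\ka(v(I)-z)|\le C_Ye^{-\al L}$.
\end{itemize}
\end{lll}

\begin{proof}
(1) If $p_u>0$ and $u$ is more than $2\ell$ from all centers, then $u$ contributes $1$ to $J$. So only points within $2\ell$ of a center occur. Wherever the first two factors of $p_u$ are nonzero, the third is therefore $0$ or $1$, and so it is locally constant. This gives the first three claims.

Along $V'$, the derivative of $\langle z,v_u\rangle$ is $\ka(\langle v(I),v_u\rangle-\langle z,v_u\rangle)$. Since $u\notin\supp I$, we have $|\langle v(I),v_u\rangle|\le\zeta/10$. Also $\theta'(\langle z,v_u\rangle/\zeta)$ vanishes unless $\zeta\le\langle z,v_u\rangle\le2\zeta$. Hence $|V'p_u|\le C$, and $\|V'\G\|\le C_1:=C\,|B(1,3\ell)|$.

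(2) By (\ref{dS}), the equation $\dot\Phi_b=0$ with $\dot s=1$ reads
$$\dot z=\ka(v(I)-z)-e^{-\ka s}\p_\nu S\,\dot\nu,\qquad\p_\nu w\,\dot\nu=-\ka w+\dot\G .$$
Substituting the first equation in the second gives
$$\big(\p_\nu w+O(C_Ye^{-\al L}/\zeta)\big)\,\dot\nu=-\ka w+V'\G .$$
By (\ref{dw}) and the choice of $L$, the operator on the left has an inverse of norm at most $3$. So the Jacobian of $\Phi_b$ in $(\nu,z)$ is invertible, and $\|\dot\nu\|\le3(C_1+1)$. The bound on $\dot z$ follows from (\ref{dS}).
\end{proof}

The function $\Xi:=\theta(4|p|-2)\,\chi(4J)\,\chi(\|\nu-\G\|^2/\ep_0^2)$ is supported in $\UU$. We define
$$V^\w:=(1-\Xi)V'+\Xi V'' .$$
As a vector field on $Z$, it depends on $b$ only through $\w$.

\begin{lll}\label{reg}
The family $V^\w$ is $\al/8$-regular. So is the family
$$e^{-\ka s}\big(S(\nu',s')-S(\nu,s)\big),$$
evaluated at $\nu$ and regarded as a function on $Z\times Z$.
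\end{lll}

\begin{proof}
Apart from $S$, the definition of $V^\w$ locally involves finitely many quantities, each H\"older in $\w$ with exponent $\al/2$. So we need only treat $S$. Changing $s$ changes $S$ by an integral over a bounded interval, so we may assume $s=s'$. The expression is then
$$\int_0^\infty\ka e^{\ka\sigma}\,v\big(\g(\mu(\nu')-\mu(\nu),\,s+\sigma+L)\big)\,d\sigma .$$
Work on a compact set, in any $C^k$ norm, and let $\Delta:=(\w|\w')_1$. The integrand is $O(e^{(\ka-\al)\sigma})$. Composing the parallelisms along a geodesic from $1$ to $u$ shows that $v_u^\w-v_u^{\w'}=O(e^{-\al(\Delta-d(1,u))/2})$. Together with Lemma~\ref{rays}, this shows that the integrands for $\w$ and $\w'$ differ by $O(e^{\ka\sigma-\al(\Delta-\sigma)/2})$. Split the integral at $\sigma=\Delta/2$. Both parts contribute $O(e^{-\al\Delta/8})$.
\end{proof}

\subsection{The orbits.}

\begin{ppp}\label{domain}
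There is a nonempty, invariant, cocompact domain $D\subset Z$ with smooth boundary $\Omega$ such that, for every $\w$, the field $V^\w$ points strictly into $D$ along $\Omega$. It can be chosen symmetric under the reflection in the trivial line of $F$.
\end{ppp}

\begin{proof}
Let $\Psi_0:=\max\{f(\nu),\,|z|/2,\,|\tau|/A\}$. We check that each of the three functions decreases at a uniform rate along $V^\w$ where its value is in $[0.9,1.1]$.

On $\UU$ we have $f=0$ by Proposition~\ref{lyap}(3), and $|\tau|<A/4$ by the choice of $A$. So for $f$ and $\tau$ only $V'$ matters. For $f$, use Proposition~\ref{lyap}(2). For $|z|$, use $|v(I)|\le1$ and Lemma~\ref{exact}(2). If $\tau\le-A/2$, then $\dot\tau=1-\rho_0X_TH_b\ge1/2$.

If $\tau\ge A/2$, then every $u\in\supp\G$ is more than $9\ell$ higher than every center $c$. The geodesic from $c$ to $u$ therefore begins by ascending, and $T$ is supported at heights at least $b(c)+\ell-C$. By Lemma~\ref{climb}, $\dot\tau\le1-N/(2\beta)\le-1$.

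Hence $d\Psi_0(V^\w)$ is bounded above by a negative constant, for all $\w$, at the points of $\{0.9\le\Psi_0\le1.1\}$ where $\Psi_0$ is differentiable. Choose a metric on $Z$ invariant under $G$ and the reflection, and smooth $\Psi_0$ by averaging over small balls in exponential coordinates \cite{GW}. Up to an error that tends to zero with the radius, the new differential is an average of nearby old ones. The fields $V^\w$ are equicontinuous on cocompact sets. So the smoothed function decreases strictly along all of them near its level $1$. Let $D$ be the corresponding sublevel set.
\end{proof}

Every orbit of $V^\w$ in $D$ thus exists for all future time, and Lemma~\ref{morse} applies to it.

\begin{ppp}\label{settle}
There is $t_2$ such that, for every $\w$, every orbit of $V^\w$ in $D$ lies in $\{\Xi=1\}$ from time $t_2$ after its start onward.
\end{ppp}

\begin{proof}
Let the orbit start at time $s_0$ with a center $x_0$, and put $\Sigma(s):=\Sigma_{16\de}(x_0,s)$.

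\noindent{\bf Step 1.} {\it The memory becomes clean.}
By Lemma~\ref{morse}, (\ref{ultra}) and the choice of $L$, the measure $I(s)$ is supported in $\Sigma_{3\de}(x_0,s+L)$. For $s\ge s_0+t_1$, Lemma~\ref{exact}(2) gives
$$z(s)=e^{-\ka t_1}z(s-t_1)+\int_0^{t_1}\ka e^{-\ka\sigma}v(I(s-\sigma))\,d\sigma+O(C_Ye^{-\al L}/\ka).$$
So for $u$ within $3W$ of the centers,
$$\Big|\langle z(s),v_u\rangle-\int_0^{t_1}\ka e^{-\ka\sigma}I(s-\sigma)_u\,d\sigma\Big|\le\zeta/4 .$$
Hence only points of $\Sigma(s)$ contribute to $p$ or to $J$. The values $\sigma\in[L-1,L]$ contribute total mass at least $3n_0\zeta$ to $\Sigma_{4\de}(x_0,s)$. So $\langle z,v_u\rangle\ge2\zeta$ at some point of that set, and $p_u=1$ there by the choice of $W$. From now on, $|p|\ge1$ and $\supp\G\subset\Sigma(s)$.

\noindent{\bf Step 2.} {\it The centers approach $\Sigma(s)$.}
Put
$$d_s(x):=2\max\{s,m(x,x_0)\}-s-b(x),\qquad\Psi:=\sum_x\Theta(a_x)e^{\beta d_s(x)} .$$
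For $u\in\Sigma(s)$ we have $|d_s(x)-d(x,u)|\le C$. By (\ref{lower}), $\Psi\ge C^{-1}\eta\,e^{\beta d_s(c)}$ for each center $c$. Each point of $\supp T$ either lies in $\Sigma(s)$ or has $d_s\le d_s(c)-\ell+C$. Since $\eta=e^{-\beta\ell/2}$, inequality (\ref{convex}) gives a constant $C_3$, depending only on $(G,d)$, such that $X_T\Psi\le-\Psi/2$ when $\Psi\ge C_3$. On $\UU$ we have $\Theta(a_x)\le\G_x$. So, after enlarging $C_3$, we also have $\Xi=0$ when $\Psi\ge C_3$.

Suppose that $\Psi\ge C_3$. If $\tau\ge-A/4$, then $\dot\Psi\le(\beta-N/2)\Psi\le-\Psi$. If $\tau<-A/4$, then every active point has $b(x)>s$. So $\p_sd_s(x)=-1$, and again $\dot\Psi\le-\Psi$. The initial value of $\Psi$ is bounded, so after a bounded time $\Psi\le C_3$ permanently. Every center is then within $\ell$ of every point of $\Sigma(s)$. Consequently $J=0$, $T=\G$ and $\rho(\tau)=N$.

\noindent{\bf Step 3.} {\it The position approaches $\G$.}
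Now $\nu-\G\in E_\nu$, and $X_\G(\nu)-(\G-\nu)$ is orthogonal to $E_\nu$. By Lemma~\ref{exact}(1), the derivative of $\|\nu-\G\|$ along $V'$ is at most $-N\|\nu-\G\|+C_1$. Along $V''$ it is $-\ka\|\nu-\G\|$. So $\|\nu-\G\|$ decays at rate at least $\ka$ while it exceeds $\ep_0/2$. After a bounded time it stays below $\ep_0$, and then $\Xi=1$.
\end{proof}

\section{The charts.}

In this section the orbit spaces of the flows are identified with each other and with Euclidean spaces.

By Proposition~\ref{settle}, we can define $\Phi_b$ on all of $D$ by flowing for time $t_2$ and then applying (\ref{chart}). This map is constant on orbits, and $(\Phi_b,s)$ is a local diffeomorphism. Since $V^\w$ is transverse to $\Omega$, the restriction $\Phi_b|_\Omega$ is a local diffeomorphism too. Adding a constant to $b$ rescales $\Phi_b$. For $g\in G$, the maps $\Phi_{gb}\circ g$ and $g\circ\Phi_b$ differ by a translation. By Lemma~\ref{reg}, the {\sf normalized charts}
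\begin{equation}\label{normal}
(q,q')\mapsto e^{-\ka s(q)}\big(\Phi_b(q')-\Phi_b(q)\big),
\end{equation}
evaluated at the position of $q$, form an $\al/8$-regular family on $D\times D$.

Since $D\times\p G$ is cocompact, we obtain the following three facts.
\begin{itemize}
\item[(a)] For an invariant metric on $\Omega$, the derivative of $e^{-\ka s(q)}\Phi_b|_\Omega$ at $q$ and its inverse are uniformly bounded.
\item[(b)] There is $\ep_1>0$ with the following property. Suppose that the orbit of $q\in D$ extends backward in $D$ for time $1$. Then each point within $\ep_1e^{\ka s(q)}$ of $\Phi_b(q)$ equals $\Phi_b(q')$ for some $q'\in D$ with $s(q')=s(q)$, at distance at most $1$ from $q$.
\item[(c)] If $q,q'\in D$ have centers $x,x'$, then $|\Phi_b(q)-\Phi_b(q')|\le C'e^{\ka m(x,x')}$ for a uniform constant $C'$.
\end{itemize}
For (c), flow both points to a common time $m(x,x')+O(1)$. By Lemma~\ref{morse}, they are then a bounded distance apart.

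\begin{ppp}\label{orbits}
The map $\Phi_b$ is a bijection from the set of maximal orbits of $V^\w$ in $D$ onto $F^\w\oplus E^\w$.
\end{ppp}

\begin{proof}
Surjectivity follows from (b), applied along one orbit as $s\to\infty$.

Suppose that two orbits have the same value. Let $(\nu,z,s)$ and $(\nu',z',s)$ be their points at a large time $s$. The two sets $\Sigma(s)$ from Proposition~\ref{settle} are then within a distance depending only on $\de$. By (\ref{chart}), $w=w'$, and this vector tends to $0$ as $s\to\infty$. By (\ref{chart}) and Lemma~\ref{rays},
$$|z-z'|\le C_Ye^{-\al L}\,|\mu(\nu)-\mu(\nu')|_1\le C_Ye^{-\al L}\|\nu-\nu'\|.$$
The weights $p_u$ and $p'_u$ vanish outside the two sets $\Sigma(s)$. On those sets, their third factors all equal $1$. Hence $\|\G-\G'\|\le C_Y|z-z'|/\zeta$. Finally, $\nu-\G$ and $\nu'-\G'$ are the values at $\nu$ and $\nu'$ of the same parallel section $w$. Therefore
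$$\|\nu-\nu'\|\le C_Y\big(e^{-\al L}/\zeta+|w|\big)\,\|\nu-\nu'\| .$$
For large $s$, the coefficient on the right is less than $1$. So $\nu=\nu'$ and $z=z'$, and the orbits coincide.
\end{proof}

Let $M:=\Omega\sqcup\p G$ be the usual compactification of the proper cocompact $G$-space $\Omega$. A sequence in $\Omega$ converges to $\xi\in\p G$ when its centers do. If $x,x'\to\xi\ne\w$, then $m(x,x')\to-\infty$. So by (c), $\Phi_b|_\Omega$ extends continuously to $M\setminus\{\w\}$.

\begin{ppp}\label{homeo}
The map $\Phi_b:M\setminus\{\w\}\to F^\w\oplus E^\w$ is a homeomorphism. It sends $\p G\setminus\{\w\}$ into $F^\w\oplus0$.
\end{ppp}

\begin{proof}
A maximal orbit in $D$ either starts at a unique point of $\Omega$, or exists for all $s\in\rr$. In the second case, Lemma~\ref{morse} shows that its centers converge as $s\to-\infty$ to some $\xi\ne\w$. Its value is then $\Phi_b(\xi)$, by (c). The $E^\w$-component of this value is $e^{\ka s}w$ for every $s$, with $w$ bounded, so it is $0$.

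Conversely, let $\xi\ne\w$. Take $q_j\in D$ whose centers $x_j$ converge to $\xi$ within a bounded distance of a geodesic from $\w$ to $\xi$. By (c), $|\Phi_b(q_j)-\Phi_b(\xi)|=O(e^{\ka b(x_j)})$. Flow $q_j$ for a bounded time and apply (b). We find that the orbit with value $\Phi_b(\xi)$ passes within a bounded distance of every $q_j$. So it exists for all time and comes from $\xi$. With Proposition~\ref{orbits}, this proves that $\Phi_b$ is bijective on $M\setminus\{\w\}$.

Given a bounded set of values, (b) shows that all orbits with these values pass near one fixed point of $D$ at one fixed time. By Lemma~\ref{morse}, their earlier centers $x$ have $m(x,1)=(x|\w)_1+b(1)$ bounded above. So these orbits come from a compact subset of $M\setminus\{\w\}$. Thus $\Phi_b$ is proper, and a proper continuous bijection between these spaces is a homeomorphism.
\end{proof}

Write $\Phi_\w:=\Phi_b$ for the height toward $\w$ with $b(1)=0$. The dilatation of an invertible linear map $\lambda$ is $\|\lambda\|\,\|\lambda^{-1}\|$.

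\begin{ttt}\label{atlas}
Let $G$ be an infinite hyperbolic group and $r\ge1$ an integer. There are a compact $G$-space $M\supset\p G$ and, for each $\w\in\p G$, a homeomorphism $\Phi_\w$ of $M\setminus\{\w\}$ onto a Euclidean space, such that the following hold.
\begin{itemize}
\item[(1)] $G$ acts on $M$ as a convergence group with limit set $\p G$, and cocompactly on $M\setminus\p G$.
\item[(2)] Each map $\Phi_{g\w}\circ g\circ\Phi_\w^{-1}$ is a similarity.
\item[(3)] The maps $\Phi_{\w'}\circ\Phi_\w^{-1}$ are $C^r$ diffeomorphisms with uniformly bounded dilatation.
\end{itemize}
\end{ttt}

\begin{proof}
Part (1) follows from the corresponding property of $G\cup\p G$. Part (2) was noted at the beginning of this section.

For (3), let $b,b'$ be the heights that define $\Phi_\w,\Phi_{\w'}$. The map $\Upsilon:=\Phi_{\w'}\circ\Phi_\w^{-1}$ is a homeomorphism, and it is smooth on $\Phi_\w(\Omega)$. Let $q\in\Omega$ have a center $x$. Near $q$, the normalized charts (\ref{normal}) for $\w$ and $\w'$ differ by $O(e^{-\al(\w|\w')_x/8})$ in $C^{r+1}$. By (a), their transition map differs from the identity by the same order at the origin, together with its derivatives up to order $r+1$. Undoing the normalization, we get at $\Phi_\w(q)$
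$$\|D\Upsilon\|=O\big(e^{\ka(b'(x)-b(x))}\big),\qquad\|D^j\Upsilon\|=O\big(e^{\ka b'(x)-j\ka b(x)-\al(\w|\w')_x/8}\big)$$
for $2\le j\le r+1$.

Fix $\xi\in\p G\setminus\{\w,\w'\}$. For $x$ in a small neighborhood of $\xi$, the numbers $-b(x)$, $-b'(x)$ and $(\w|\w')_x$ all equal $d(1,x)$ up to a bounded error. Since $r\ka=\al/8$, all derivatives of $\Upsilon$ of order at most $r+1$ are bounded near $\Phi_\w(\xi)$.

By Proposition~\ref{homeo}, $\Upsilon$ is smooth off the linear subspace $F^\w\oplus0$, whose codimension is at least $2$. Two points of a ball outside that subspace are joined, in the ball and outside the subspace, by a path of length at most twice their distance. So the derivatives of $\Upsilon$ of order at most $r$ are Lipschitz there and extend continuously. Hence $\Upsilon$ is $C^r$, and by symmetry so is its inverse.

By (a), the dilatation of $\Upsilon$ on $\Phi_\w(\Omega)$ is bounded independently of $\w$ and $\w'$. By continuity, the same bound holds everywhere.
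\end{proof}

\section{Quasiconformal actions of hyperbolic groups.}

It remains to identify the smooth structure. Recall from \cite{GM} that a uniformly quasiconformal group on $S^n$ is discrete exactly when it is a discrete convergence group.

\begin{ttt}\label{main}
Let $G$ be a hyperbolic group and $r\ge1$ an integer. For some $n$, there is an action of $G$ on the closed ball $B^{n+1}$ by $C^r$ diffeomorphisms whose restriction to $S^n$ is faithful, discrete and uniformly quasiconformal. Its limit set is a subset of $S^n$ equivariantly homeomorphic to $\p G$. The action on the complement of the limit set, in the ball or in the sphere, is proper and cocompact.
\end{ttt}

\begin{proof}
A finite group has a faithful orthogonal action, so assume that $G$ is infinite. By Theorem~\ref{atlas}, the maps $\Phi_\w$ form a $C^r$ atlas on $M$, and $G$ acts by $C^r$ diffeomorphisms.

Cover $M$ by two compact sets, each contained in the domain of one chart. On them, any continuous Riemannian metric on $M$ is comparable to the Euclidean metrics of the charts. In these charts, each $g\in G$ is a similarity followed by a transition map on a dense set. So the dilatations of the elements of $G$ are uniformly bounded.

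Let $z_0$ be the coordinate along the trivial line of $F$. Along $V^\w$ it satisfies $\dot z_0=-\ka z_0$, and the corresponding coordinate of $\Phi_\w$ is $e^{\ka s}z_0$. So the invariant set
$$M_+:=\{q\in\Omega: z_0\ge0\}\cup\p G$$
is a closed half-space in every chart, and $\p G$ lies in its boundary. Thus $M_+$ is a compact $C^r$ manifold with boundary. It is homeomorphic to a closed ball, being the one-point compactification of a closed half-space. Its dimension $n+1$ is at least $6$. Give it a compatible $C^\infty$ structure. By the $h$-cobordism theorem \cite[\S9]{Mi}, it is diffeomorphic to $B^{n+1}$.

Dilatation does not increase under restriction to the boundary. Discreteness and the statements about the limit set follow from Theorem~\ref{atlas}(1).

Suppose that $g$ acts trivially on $\p M_+$. It fixes a point of $\Omega$, so it has finite order. It also fixes each $\w$. In the chart $\Phi_\w$ it is a similarity that fixes the boundary hyperplane pointwise, so it acts trivially on $E^\w$. By (\ref{faithful}), $g=1$.
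\end{proof}

Cocompact lattices in $Sp(k,1)$, $k\ge2$, are infinite hyperbolic groups with property (T). So Theorem~\ref{main} has the following consequence.

\begin{ccc}
There are infinite, discrete, uniformly quasiconformal groups with property (T).
\end{ccc}

Gromov conjectured that a random group has no smooth action on any compact manifold, and Fisher and Silberman \cite{FS} prove results in this direction for volume preserving actions. Random groups of density less than $1/2$ are hyperbolic with high probability. By Theorem~\ref{main}, they act faithfully on spheres with any finite degree of smoothness. The theorem also applies to the hyperbolic group that is shown in the preprint \cite{O} not to be residually finite.

In our construction, $n$ depends on both $G$ and $r$. We do not know whether every hyperbolic group has a faithful $C^\infty$ action on a closed manifold.

\end{document}
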